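\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\begin{document}

\centerline{\bf MOTIVIC QUANTUM COHOMOLOGY AND BIRATIONAL MORPHISMS}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{ABSTRACT.} We prove a push--forward formula for Gromov--Witten virtual classes along an arbitrary birational morphism $X\to Y$ of smooth projective varieties. After one fixed class is inserted at sufficiently many points, the virtual classes of $X$ push forward to the virtual class of $Y$, up to cycles of lower dimension. The formula holds in Chow groups, in all genera and degrees, with no assumption on the exceptional locus.

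\bigskip

\centerline{\bf 0. Introduction: Functoriality of Quantum Cohomology}

\medskip

{\bf 0.1. A summary.} Let $k$ be an algebraically closed field of characteristic zero. For a smooth projective variety $V$, a genus $g$, a finite set of labels $\Sigma$ and a curve class $\beta$, Behrend [Beh1] constructed the virtual class
$$
J_{g,\Sigma}(V,\beta)\in A_*(\Mb_{g,\Sigma}(V,\beta)).
$$
Its images in $A_*(V^\Sigma\times\Mb_{g,\Sigma})$ are the Gromov--Witten correspondences. They make the motives of the moduli spaces of curves act on the motive of $V$.

Manin and Smirnov [MaS, 0.1] point out that this structure, unlike the cup product, has no evident functoriality in $V$. They take the theorem on flops in [LeLW] as a sign that a hidden functoriality exists. Their plan for computing the quantum cohomology of $\Mb_{0,n}$ also asks for comparison formulas along birational morphisms [MaS, 5.4].

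Let $\pi:X\to Y$ be a birational morphism of smooth connected projective varieties. Let $Z\subset Y$ be the smallest closed subset outside which it is an isomorphism. Composition with $\pi$ and stabilization give morphisms
$$
\overline\pi:\ \Mb_{g,\Sigma}(X,\alpha)\to\Mb_{g,\Sigma}(Y,\pi_*\alpha).
$$
One might hope that $\overline\pi_*$ carries the virtual class to the virtual class when $\alpha$ is pulled back from $Y$. This fails already for the blow--up of a point in the plane, with $g=1$ and $\alpha=0$ (see 5.2). The error comes from curves with components mapped into $Z$. We show that it can always be cancelled by inserting a single class, independent of the genus and the degree.

\medskip

{\bf 0.2. Results of this paper.} Fix $(g,\Sigma,\beta)$ with $\beta\ne0$ or $2g-2+|\Sigma|>0$. Let $R$ be a finite set of auxiliary labels, and let
$$
\varphi:\ \Mb_{g,\Sigma\sqcup R}(Y,\beta)\to\Mb_{g,\Sigma}(Y,\beta)
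$$
forget them. For an integer $K\ge1$, define an open substack $U_K$ of the source as follows. If $\overline C$ is the curve obtained by applying $\varphi$, then each irreducible component of $\overline C$ must contain at least $K$ distinct smooth points of $\overline C$ which are images of $R$--labeled points.

\medskip

{\bf 0.2.1. Theorem.} {\it There exist an exceptional divisor $F$ on $X$, with $-F$ ample over $Y$, and a Laurent series
$$
s\in A^*(X)((q)),\qquad s=1+(\text{terms of positive codimension}),
$$
with the following property. For each $(g,\Sigma,\beta)$ there is $K$ such that for every $R$ we have, in $A_*(U_K)((q))$,
$$
\sum_{\pi_*\alpha=\beta}q^{-(F,\alpha)}\ \overline\pi_*\Big(\prod_{r\in R}ev_r^*(s)\cap J_{g,\Sigma\sqcup R}(X,\alpha)\Big)\ \equiv\ J_{g,\Sigma\sqcup R}(Y,\beta)
\eqno(0.1)
$$
modulo cycles of dimension smaller than that of the right hand side.}

\medskip

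Each coefficient of the left hand side is a finite sum. The theorem says that its components of dimension greater than the virtual dimension for $Y$ vanish, and that its component of that dimension is the virtual class of $Y$. The auxiliary labels can then be removed.

\medskip

{\bf 0.2.2. Theorem.} {\it For each $(g,\Sigma,\beta)$ there exist $R$ and finitely many nonzero classes $P_\alpha$ such that
$$
J_{g,\Sigma}(Y,\beta)=\sum_{\pi_*\alpha=\beta}(\varphi\circ\overline\pi)_*\big(P_\alpha\cap J_{g,\Sigma\sqcup R}(X,\alpha)\big)
\eqno(0.2)
$$
in $A_*(\Mb_{g,\Sigma}(Y,\beta))$. Each $P_\alpha$ is a polynomial in cotangent line classes, boundary divisors, and evaluation pull--backs from $A^*(X)$.}

\medskip

Formula (4.5) gives $P_\alpha$ in terms of $s$. Thus the whole motivic quantum cohomology of $Y$ is obtained from the descendant correspondences of $X$ by natural operations.

\medskip

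{\bf 0.3. Earlier work.} Comparison theorems for blow--ups of smooth subvarieties were proved by Gathmann [Ga], Hu [Hu], Lai [La] and Manolache [Mano1], [Mano2]. They restrict the genus, the dimension, the insertions or the normal bundle. The virtual push--forward theorem of [Mano2] is the closest in form to Theorem 0.2.1. It assumes that the morphism of moduli spaces has a perfect relative obstruction theory, which is what fails for $\overline\pi$ in general. Abramovich and Wise [AW] proved invariance of logarithmic virtual classes under logarithmic modifications.

For arbitrary smooth centres, degeneration gives relations between numerical invariants: see [MauPa], [HuLR]. Iritani [Ir] decomposed the quantum $D$--module of such a blow--up. His theorem, which underlies the birational invariants of [KKPY], concerns cohomology in genus zero. Our formula concerns the virtual classes themselves, in every genus, and $\pi$ need not be a composition of blow--ups with smooth centres. We do not use weak factorization.

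The idea of removing obstructions by attaching many curves to a given one is that of the combs of [KMM] and [GHS]. Here it is applied to the relative obstruction only, so $Y$ need not contain any unobstructed curve.

\bigskip

\centerline{\bf 1. Spaces of liftings}

\medskip

{\bf 1.1. Conventions.} Put $d=\dim Y$. We may assume $d\ge2$. The subset $Z$ has codimension at least two, and $X$ is the blow--up of an ideal $\cI\subset\cO_Y$ with zero set $Z$.

Chow groups have rational coefficients. Moduli of maps and fiber products are derived, and their Chow groups are those of the classical truncations. A morphism with perfect tangent complex $\mathbb T$ is {\it quasi--smooth} if $\mathbb T$ has no cohomology in degrees $\ge2$ at any geometric point. This is an open condition. We use two standard facts.

(a) A quasi--smooth morphism $p$ of Deligne--Mumford (DM) type has a virtual pull--back $p^!$. It is compatible with composition, base change, proper push--forward and operational classes ([Mano1], [Kh]). In particular, a quasi--smooth stack $M$ has a virtual class $[M]^{vir}$. For a classical local complete intersection this is the fundamental class, and for stable maps it is $J$ ([STV]).

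(b) Let $p:L\to P$ be a proper quasi--smooth morphism of DM--stacks, of relative virtual dimension $\delta$. For an integral closed $W\subset P$, the class $p_*p^![W]$ comes from $A_{\dim W+\delta}(W)$. Hence $p_*p^!=0$ if $\delta>0$. If $\delta=0$, then $p_*p^!$ is multiplication by the degree of the virtual class of a fiber, and this degree is locally constant on $P$.

\medskip

{\bf 1.2. Contractions.} A {\it contraction} is a morphism $c:(\widetilde C,\widetilde x_i)\to(C,x_i)$ of labeled prestable curves with $Rc_*\cO_{\widetilde C}=\cO_C$. It collapses some trees of rational curves. By duality, $c_*\omega_{\widetilde C}=\omega_C$.

Let $\fM=\fM_{g,\Sigma}$ be the smooth stack of prestable curves, and $\fK=\fK_{g,\Sigma}$ the stack of contractions. The source morphism $\fK\to\fM$ is \'etale (cf. [Beh2], [AW]). In fact, its tangent complex is the cone of
$$
R\Gamma\big(C,\mathbb T_C(-\textstyle\sum x_i)\big)\to R\Gamma\big(\widetilde C,(c^*\mathbb T_C)(-\textstyle\sum\widetilde x_i)\big),
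$$
and this is an isomorphism by the projection formula. So $\fK$ is smooth.

Under the target morphism $\fK\to\fM$, the smoothing parameter of a node of $C$ pulls back, up to a unit, to
$$
t_1t_2\cdots t_j.
\eqno(1.1)
$$
Here the $t_i$ are the smoothing parameters of the nodes on the chain in $\widetilde C$ joining the two branches.

\medskip

{\bf 1.3. Modifications and liftings.} Let $\cC\to P$ be a family of labeled prestable curves. A {\it modification} of $\cC$ will mean a proper representable quasi--smooth morphism $\cX\to\cC$ with a relatively ample line bundle $\cO(1)$.

A {\it lifting} is a contraction $c:\widetilde C\to C$ onto a fiber of $\cC$, together with a map $\widetilde f:\widetilde C\to\cX$ over $c$. We require that each component collapsed by $\widetilde f$ has at least three special points. Liftings form a stack
$$
L(\cX)=\coprod_e L_e(\cX),\qquad e=\deg\widetilde f^*\cO(1).
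$$
Each $L_e(\cX)$ is proper and of DM type over $P$. Indeed, its truncation is the preimage of the identity map under the morphism from stable maps into $\cX/P$ to stable maps into $\cC/P$ (add labels locally to make $\cC$ stable, which only adds points and collapsed trees to a lifting). If $P$ is of finite type, then $L_e$ is empty for $e\ll0$. If $\cX=\cC$, then $L(\cX)=P$.

\medskip

{\bf 1.3.1. Lemma.} {\it Let $\cC$ be the universal curve over $\Mb_{g,\Sigma}(Y,\beta)$. Then
$$
L(X\times_Y\cC)=\coprod_{\pi_*\alpha=\beta}\Mb_{g,\Sigma}(X,\alpha).
$$}

{\bf Proof.} A lifting determines a stable map to $X$. On truncations this is an isomorphism, by the universal property of stabilization ([BehMa]). Over $\fK$, the left hand side is open in
$$
\Map(\widetilde C,X)\times_{\Map(\widetilde C,Y)}\Map(C,Y).
$$
The morphism $\Map(C,Y)\to\Map(\widetilde C,Y)$ is \'etale because $Rc_*\cO=\cO$, and $\fK\to\fM$ is \'etale. So our morphism is \'etale, hence an equivalence.

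\medskip

{\bf 1.4. Obstructions.} Let $\cX\to C$ be a geometric fiber of a modification. Put $Ob=\mathcal H^1(\mathbb T_{\cX})$.

A {\it chart} is an open subset $C'\subset C$, a map $w:C'\to Y'$, and an identification $\cX|_{C'}=X'\times_{Y'}C'$, where $X'$ and $Y'$ are smooth DM--stacks. Its {\it normal sheaf} is
$$
\cN_w=\mathcal H^0\big(\mathrm{Cone}(\mathbb T_{C'}\to w^*T_{Y'})\big).
$$
Over the chart, $Ob$ is the cokernel of the map from the pull--back of $T_{X'}$ to the pull--back of $\cN_w$. Therefore a homomorphism $\chi:\widetilde f^*Ob\to\omega_{\widetilde C}$ induces, by adjunction,
$$
\chi_w:\ \cN_w\to c_*\omega_{\widetilde C}|_{C'}=\omega_C|_{C'}.
$$
Moreover, $\chi$ vanishes over an open subset of $C'$ exactly when $\chi_w$ does.

\medskip

{\bf 1.4.1. Lemma.} {\it (i) If $\Hom(\widetilde f^*Ob,\omega_{\widetilde C})=0$, then $L(\cX)\to P$ is quasi--smooth at $\widetilde f$.

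(ii) Suppose that over a chart the modification is an isomorphism outside finitely many points. Then every $\chi$ vanishes over this chart.}

{\bf Proof.} (i) Without labels, $L(\cX)$ is open in the stack of all maps from prestable curves to fibers of $\cX\to P$. Its relative tangent complex is
$$
R\Gamma\big(\widetilde C,\mathrm{Cone}(\mathbb T_{\widetilde C}\to\widetilde f^*\mathbb T_{\cX})\big).
$$
The cone has no cohomology sheaves above degree one, and its $\mathcal H^1$ is a quotient of $\widetilde f^*Ob$. So the only possible cohomology in degrees $\ge2$ is a quotient of $H^1(\widetilde C,\widetilde f^*Ob)$. This group vanishes by Serre duality. Adding labeled points is a smooth operation, and the conditions $c(\widetilde x_i)=x_i$ are quasi--smooth.

(ii) The sheaf $Ob$ vanishes over all but finitely many points of $C'$, and so does $\chi_w$. But $\omega_C$ has no nonzero sections with finite support.

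\medskip

{\bf 1.5. Strategy.} We attach a curve in $Y$, a {\it tooth}, at each $R$--labeled point. In section 2 we show that teeth in sufficiently general directions make the space of liftings quasi--smooth of virtual degree one. In section 3 we construct a family of teeth through all points of $Y$; their liftings define $s$. In section 4 we compute the virtual class of liftings in two ways, and obtain the two sides of (0.1).

\bigskip

\centerline{\bf 2. Liftings of one comb}

\medskip

{\bf 2.1. Notation.} A {\it comb} is a prestable curve $C=C_0\cup\bigcup_{r\in R}T_r$. Here the {\it handle} $C_0$ and the pairwise disjoint teeth $T_r$ are connected, and $T_r$ meets $C_0$ at one node $x_r$.

Let $f:C'\to Y$ be a map from an open neighbourhood $C'$ of $C_0$. We assume that $f|_{T_r}$ is an immersion at $x_r$, with tangent line $v_r\subset T_{f(x_r)}Y$. Let $\cE$ be the vector bundle on $C_0$ whose sections are the sections of $f^*T_Y$ with at most a simple pole at each $x_r$, with polar part in $v_r$.

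Call the comb {\it good} if
$$
H^1(C_0,\fm_x\cE)=0\qquad\text{for all }x\in C_0.
\eqno(2.1)
$$
Equivalently, $\cE$ is globally generated and $H^1(\cE)=0$. This is an open condition on the handle and the lines $v_r$.

\medskip

{\bf 2.1.1. Lemma.} {\it For a good comb, $\cN_0:=\cN_f|_{C_0}$ is globally generated and $H^1(C_0,\cN_0)=0$.}

{\bf Proof.} Near $x_r$, write $C$ as $xy=0$, with $C_0$ given by $y=0$, and extend $f$ to the $(x,y)$--plane. Then $\cN_f$ is the quotient of $f^*T_Y\oplus\cO\epsilon$ by the relations
$$
\partial_xf+y\epsilon=0,\qquad\partial_yf+x\epsilon=0.
$$
The bundle $\cE$ is generated by $f^*T_Y|_{C_0}$ and $x^{-1}\partial_yf$. Sending the last section to $-\epsilon$, we extend $f^*T_Y|_{C_0}\to\cN_0$ to a map $\cE\to\cN_0$. Its cokernel has finite support. So (2.1) implies $H^1(\fm_x\cN_0)=0$ for all $x$, which gives both statements.

\medskip

{\bf 2.2. Proposition.} {\it Suppose that a fiber of a modification $\cX\to\cC\to P$ is covered by charts and satisfies the following conditions.

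(a) The curve is a good comb, and the modification is $X\times_YC'$ over $C'$.

(b) Over each tooth, the modification is an isomorphism outside a finite set.

Then $L(\cX)\to P$ is quasi--smooth at all liftings of this fiber.}

{\bf Proof.} Let $\chi:\widetilde f^*Ob\to\omega_{\widetilde C}$. By (b) and Lemma 1.4.1(ii), $\chi$ vanishes over $C\setminus C_0$. Hence $\chi_f$ takes values in the subsheaf $\omega_{C_0}\subset\omega_C$ of sections vanishing on the teeth. So it lies in $\Hom(\cN_0,\omega_{C_0})=H^1(\cN_0)^\vee=0$. Thus $\chi=0$, and Lemma 1.4.1(i) applies.

\medskip

{\bf 2.3. Proposition.} {\it Let $f:C\to Y$ be a good comb with smooth teeth, such that $f^{-1}(Z)\subset C_0$. Let $\cX=X\times_YC$, with $\cO(1)$ induced by a positive power of $\cI\cO_X$. Then the zero--dimensional component of $[L_e(\cX)]^{vir}$ has degree $1$ for $e=0$, and degree $0$ otherwise.}

{\bf Proof.} We will deform the modification to the trivial one. The map $f$ itself need not move, so we first remove a point $p_r\ne x_r$ from each tooth. Call the remaining curve $C^\circ$.

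The kernel of $\cN_f|_{C^\circ}\to\cN_0$ is supported on affine curves, so it has no $H^1$. By Lemma 2.1.1, $H^1(C^\circ,\cN_f)=0$, and finitely many sections $\nu_1,\dots,\nu_l$ over $C^\circ$ generate $\cN_f$ at all points of $C_0$.

Deformations of the map $C^\circ\to Y$, with varying source, are governed by $\mathrm{Cone}(\mathbb T_{C^\circ}\to f^*T_Y)$: see [Il]. Its $\mathbb H^1$, the obstruction space, equals $H^1(C^\circ,\cN_f)=0$. Its $\mathbb H^0$ surjects onto $H^0(C^\circ,\cN_f)$. Hence there is a formal deformation
$$
\widehat f:\ \widehat\cC^\circ\to Y\qquad\text{over }\Lambda=k[[z_1,\dots,z_l]]
$$
whose Kodaira--Spencer classes map to the $\nu_i$.

The map $\widehat f$ is formally smooth at each point of $C_0$. At a smooth point of $C$, the $\nu_i$ and the derivative along $C$ span $T_Y$. At a node, write $\widehat\cC^\circ$ as $xy=\tau(z)$. By the presentation of $\cN_f$ used in 2.1.1, the $\nu_i$ generate $\cN_f$ there exactly when $(xy-\tau,\widehat f)$ has surjective differential.

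On the smooth affine curve $T_r\setminus\{x_r,p_r\}$, the deformation of the source is trivial. Glue in the trivial deformation of $T_r\setminus\{x_r\}$. We obtain a formal deformation of the proper curve $C$. Since $f^{-1}(Z)\subset C_0$, the ideal generated by $\widehat f^{-1}\cI$ extends to it as the unit ideal near the $p_r$.

By Grothendieck's existence theorem, these data come from a curve $\cC_\Lambda$ over $\mathrm{Spec}\,\Lambda$ and an ideal $\cI_\Lambda$ on it. Extend the labeled points arbitrarily. Let $\cX_\Lambda$ be the blow--up of $\cI_\Lambda$, with the same power of the tautological line bundle as $\cO(1)$.

Blowing up commutes with flat base change. So over the completed local rings at points of $C_0$, the morphism $\cX_\Lambda\to\cC_\Lambda$ is a flat base change of $\pi$. Over the other closed points it is an isomorphism. It is therefore quasi--smooth. For the same reason, its completion over $\widehat\cC^\circ$ is the derived fiber product $X\times_Y\widehat\cC^\circ$, and its derived closed fiber is $\cX$.

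By flatness again, the zero set of $\cI_\Lambda$ has codimension at least two in $\cC_\Lambda$. So it misses the generic fiber. There the modification and $\cO(1)$ are trivial, and the space of liftings is one reduced point, with $e=0$.

By Proposition 2.2, $L_e(\cX_\Lambda)\to\mathrm{Spec}\,\Lambda$ is quasi--smooth along the closed fiber. Being proper, it is quasi--smooth everywhere. It descends to a finitely generated subalgebra of $\Lambda$, and 1.1(b) completes the proof.

\bigskip

\centerline{\bf 3. A universal family of teeth}

\medskip

Our teeth will be complete intersection curves. Such curves acquire singularities on $Z$, and their stable reductions then have components collapsed into $Z$. This would violate condition 2.2(b). However, the modification of a tooth has to come from $X$ only near the point of attachment. We will therefore change it over the singular points.

\medskip

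{\bf 3.1. Complete intersections.} Fix a very ample $\cO_Y(1)$ and an ample effective divisor $A\supset Z$, with ideal $I_A$. Let $G$ be the Grassmannian of $(d-1)$--dimensional subspaces $W\subset H^0(\cO_Y(m))$. Let $\cT\subset Y\times G$ be the family of their zero schemes $T_W$.

Locally, $T_W$ is given by a tuple $\Phi$ of $d-1$ equations. Let $Jac$ be the ideal of maximal minors of the differential $d\Phi$ along $Y$. Let $S\subset\cT$ be the subscheme defined by $I_A\cdot Jac$. Call $W$ {\it moderate} if $S_W$ is finite, and the sum of its lengths at the singular points of $T_W$ is at most $m$. In this case $T_W$ is a reduced curve with no component in $A$.

\medskip

{\bf 3.1.1. Lemma.} {\it Given $b$, for $m\gg0$ the subspaces which are not moderate lie in a closed subset of codimension $\ge b$ in $G$.}

{\bf Proof.} We use a standard argument of Tougeron [To]. The condition that $(\Phi)+I_A\cdot Jac$ has colength $\ge j$ at $y$ depends only on the $j$--jet of $\Phi$ at $y$. It defines a closed subset of the bundle of $j$--jets over $Y$. Its codimension does not depend on $m$ and does not decrease with $j$.

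This codimension tends to infinity. Otherwise it would be eventually constant, and some component of minimal codimension would persist for all $j$. We would get a finite jet all of whose extensions have infinite colength. But by Bertini's theorem, a general polynomial extension defines a curve which, away from $y$, is smooth and meets $A$ in finitely many points.

Choose $j$ for which this codimension is at least $b+d$. For $m\ge j$, all local lengths of $S_W$ are then less than $j$, outside codimension $b$ in $G$.

Next, being singular at a given point imposes $d+1$ conditions on $\Phi$. For $m\ge2b$, these conditions at $b$ distinct points are independent. So $T_W$ has fewer than $b$ singular points, outside codimension $b$. It suffices to take $m\ge\max(2b,bj)$.

\medskip

Let $G^\circ$ be the complement of the closure of the locus that is not moderate. Restrict $\cT$ to $G^\circ$. Then $\cD=\cT\cap(A\times G^\circ)$ is a relative Cartier divisor, of some degree $n>0$. Denote by $h$ the arithmetic genus of the curves $T_W$.

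Let $B\subset\cT$ be the smooth locus of $\cT\to G^\circ$. Taking the tangent line gives a morphism from $B$ to the bundle $\mathbf P(T_Y)$ of lines in $T_Y$.

\medskip

{\bf 3.1.2. Lemma.} {\it For $m\gg0$, $B$ is open in an affine bundle over $\mathbf P(T_Y)$. Moreover, there exist an affine bundle $B_0\to\mathbf P(T_Y)$ and a morphism $\iota:B_0\to B$ over $\mathbf P(T_Y)$.}

{\bf Proof.} Consider all pairs $(y,W)\in Y\times G$ such that $y\in T_W$ and $d\Phi$ has rank $d-1$ at $y$. Fix $y$ and the tangent line $v$. The forms vanishing to first order along $v$ surject onto $(T_yY/v)^\vee\otimes\cO(m)|_y$, and $W$ is a splitting of this surjection. So these pairs form an affine bundle $\widetilde B$ over $\mathbf P(T_Y)$. It is smooth over $G$, so $\widetilde B\setminus B$ has codimension $\ge b$.

By Jouanolou's device, choose an affine bundle $B_0$ whose total space is affine. Take $b>\dim B_0$. The pull--back of $\widetilde B$ to $B_0$ is a globally generated vector bundle. Its general section avoids a subset of codimension $\ge b$.

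\medskip

We fix $m$ and $\iota$ from now on.

\medskip

{\bf 3.2. Nodal models.} Let $\mathcal H$ be the stack of the following data: a prestable curve $T$ of genus $h$; an effective divisor $D$ of degree $n$ in its smooth locus; and a map $T\to Y$ in the class of $T_W$, such that $\omega_T(D/n)$ has positive degree on each collapsed component. Notice that a rational component with only one node cannot be collapsed.

Ordering the points of $D$, we get a finite flat cover of $\mathcal H$ by the stack of weighted stable maps with all weights $1/n$. That stack is proper ([BaMa]). So $\mathcal H$, taken with its classical structure, is a proper DM--stack.

Let $G^{sm}\subset G^\circ$ be the locus of smooth curves. The pairs $(T_W,\cD_W)$ define a map $G^{sm}\to\mathcal H$. Let $Q\subset G^\circ\times\mathcal H$ be the closure of its graph. Let $G'$ be the functorial resolution of the normalization of $Q$. Then $G'\to G^\circ$ is proper, and is an isomorphism over $G^{sm}$.

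Over $G'$ we have a nodal curve $\cT'$, a relative divisor $\cD'$ in its smooth locus, and a morphism $\cT'\to\cT\times_GG'$. Put $B'=B\times_GG'$.

\medskip

{\bf 3.2.1. Proposition.} {\it (i) The morphism $\cT'\to\cT\times_GG'$ is an isomorphism over $B'$, and identifies $\cD'$ with $\cD$ there.

(ii) The projection $u:B'\to Y$ is smooth.}

{\bf Proof.} (i) We prove this over $Q$. Each point of $Q$ is the image of the closed point of a discrete valuation ring whose generic point maps to $G^{sm}$. Over this ring, the nodal model is a normal surface mapping birationally to $\cT$.

Near a smooth point of the closed fiber, the surface $\cT$ is regular. So an exceptional fiber over such a point is a tree of rational curves, attached at one point to the rest of the curve. It would contain a collapsed rational component with one node, which is excluded. Thus the morphism is an isomorphism over the smooth locus on each fiber, and hence in the family, by flatness. The two relative divisors agree there because they agree generically.

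(ii) Let $W\in G^\circ$, let $y$ be a smooth point of $T_W$, and let $v\in T_yY$. We will find a vector field $\xi$ near $W$ such that $(v,\xi(W))$ is tangent to $B$ and $\xi$ lifts to $G'$. Then $du$ is surjective at all points of the smooth stack $B'$ over $(y,W)$, which proves the claim.

Pass to an affine \'etale neighbourhood $O$ of $W$ over which $S=S_1\sqcup S_2$, with the fiber of $S_1$ at $W$ supported exactly on the singular points of $T_W$. After shrinking $O$, all singular points of all fibers lie in $S_1$.

Let $N$ be the normal bundle of $\cT$ in $Y\times G$. A vector field $\xi$ on $O$ defines a section $\xi\Phi$ of $N$. Forms of degree $m$ surject onto the sections over any subscheme of length $\le m+1$. Since $W$ is moderate, Nakayama's lemma gives, after shrinking $O$, a field $\xi$ with
$$
\xi\Phi|_{S_1}=0,\qquad(\xi\Phi)(y)=-d\Phi(v).
$$
The second equality says that $(v,\xi(W))$ is tangent to $B$.

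Shrinking $O$ again, choose an affine open $\Omega\subset\cT_O\setminus S_2$ containing $S_1$. The ideal $Jac$ annihilates the cokernel of $d\Phi:T_Y\to N$. So on $\Omega$ the first equality gives
$$
\xi\Phi\in I_A\cdot Jac\cdot N\subset d\Phi(I_A\cdot T_Y).
$$
Write $\xi\Phi=-d\Phi(\xi')$ with $\xi'\in I_A\cdot T_Y$. Then $(\xi',\xi)$ is a vector field on $\Omega$ which lifts $\xi$ and preserves $\cD$.

Let $\theta$ be the automorphism of $O[\varepsilon]$, $\varepsilon^2=0$, defined by $\xi$. We have shown that the pairs $(\cT,\cD)[\varepsilon]$ and $\theta^*(\cT,\cD)[\varepsilon]$ are isomorphic over $\Omega$.

Over $Q_O[\varepsilon]$, take the constant deformation of the nodal model above $\Omega$. Glue it, by this isomorphism and (i), to the smooth locus of $\theta^*\cT[\varepsilon]$. We get a nodal curve with a divisor, mapping to $\theta^*\cT[\varepsilon]$ and hence to $Y$. This is a morphism $Q_O[\varepsilon]\to O\times\mathcal H$ covering $\theta$. Over $G^{sm}$ it factors through the graph, so it factors through $Q_O$.

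Thus $\xi$ lifts to a vector field on $Q_O$. In characteristic zero, vector fields lift to the normalization ([Se]) and to the functorial resolution ([GKK], section 4). This completes the proof.

\medskip

{\bf 3.3. The modification of the teeth.} By (i), regard $B'$ as an open substack of $\cT'$. The ideal $u^{-1}\cI\cdot\cO_{B'}$ and the unit ideal on $\cT'\setminus\cD'$ agree on the overlap. Extend them to a coherent ideal on $\cT'$.

Blow up this ideal. Then apply functorial resolution over the smooth locus of $\cT'\to G'$, which contains $\cD'$. By (ii), the blow--up over $B'$ is $X\times_YB'$ and is already smooth. So all centres of the resolution lie over the closed subset $\cD'\setminus B'$. We obtain a projective morphism
$$
\cX_T\to\cT'
$$
with the following properties.

(a) It is an isomorphism outside $\cD'$, and $\cD'$ is finite over $G'$.

(b) Near $\cD'$ it is a morphism of smooth stacks. Hence it is quasi--smooth, and each of its fibers over $G'$ is covered by charts.

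(c) Over $B'$ it equals $X\times_YB'$.

Choose a relatively ample $\cO(1)$ by twisting a power of the tautological bundle of the blow--up by exceptional divisors of the resolution. Over $B'$ it is the pull--back of a positive power of $\cI\cO_X$. We write this power as $\cO_X(-F)$. This defines $F$.

\medskip

{\bf 3.4. The class $s$.} Pull back $\cX_T\to\cT'$ along $B'\to G'$, and label the diagonal section. This is our family of pointed teeth over $B'$. Let $L_T=\coprod_eL_{T,e}$ be its space of liftings. By 3.3 and Lemma 1.4.1, $L_T$ is quasi--smooth.

Evaluation at the labeled point gives proper morphisms
$$
ev:\ L_{T,e}\to X\times_YB'\to X\times_YB.
$$
The last variety is smooth. Put
$$
\widetilde s=\sum_eq^e\,ev_*[L_{T,e}]^{vir}\in A^*(X\times_YB)((q)).
$$
By homotopy invariance, $A^*(X\times_YB_0)=A^*(\mathbf P(\pi^*T_Y))$. Let $\eta$ be the relative hyperplane class of this projective bundle, and $pr$ its projection to $X$. Define
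$$
s=pr_*\big(\eta^{d-1}\cdot\iota^*\widetilde s\,\big).
\eqno(3.1)
$$
A general tooth misses $Z$. So the components of $\widetilde s$ and $s$ in codimension zero equal $1$.

\bigskip

\centerline{\bf 4. The push--forward formula}

\medskip

{\bf 4.1. Preparation: geometry.} Fix $(g,\Sigma,\beta)$ and put $M_0=\Mb_{g,\Sigma}(Y,\beta)$. Denote its virtual dimension by $D_0$. Let $M_X$ be the preimage of $U_K$ in $\coprod_\alpha\Mb_{g,\Sigma\sqcup R}(X,\alpha)$. Using evaluation at the $R$--labeled points, put
$$
P=U_K\times_{Y^R}B^R,\qquad P'=U_K\times_{Y^R}(B')^R,\qquad P_X=M_X\times_{Y^R}B^R.
$$
The morphism $P\to U_K$ is smooth. The morphism $P'\to P$ is proper and quasi--smooth. We write $\overline\pi$ also for $P_X\to P$.

Over $P'$, attach the $r$--th tooth to the universal curve at its $r$--th point. We get a family of combs $\cC$. It has a map to $Y$ on the open subset formed by the handle and the parts of the teeth lying in $B'$. On this subset take the pull--back of $X$. On the complement of the handle take the pull--back of $\cX_T$. By 3.3(c), these glue, with their line bundles, to a modification $\cX\to\cC$. Put $L=L(\cX)$, and consider
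$$
p:\ L\to P'\to P.
$$
Goodness of a comb depends only on the corresponding point of $P$. Let $P^{good}\subset P$ be the open substack of good combs.

\medskip

{\bf 4.2. Proposition.} {\it The stack $L$ is quasi--smooth, and
$$
\sum_eq^e\,p_*[L_e]^{vir}=\sum_\alpha q^{-(F,\alpha)}\,\overline\pi_*\Big(\prod_{r\in R}\widetilde s_r\cap[P_{X,\alpha}]^{vir}\Big).
\eqno(4.1)
$$
Here $\widetilde s_r$ is the pull--back of $\widetilde s$ by the $r$--th map $P_X\to X\times_YB$.}

{\bf Proof.} We follow the proof of the splitting axiom in [Beh1]. Let $\fK_1$ be the base change of $\fK_{g+h|R|,\Sigma}$, through its target morphism, along the gluing map
$$
\fM_{g,\Sigma\sqcup R}\times\fM_{h,1}^R\to\fM_{g+h|R|,\Sigma}.
$$
By (1.1), $\fK_1$ is locally cut out of a smooth stack by one product of coordinates for each $r$, in disjoint sets of coordinates. So it is a classical reduced local complete intersection. Its normalization is
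$$
\fK_2=\fK_{g,\Sigma\sqcup R}\times\fK_{h,1}^R.
$$
A point of the normalization chooses, for each $r$, a node over $x_r$ that separates the handle from the tooth.

Put $L_2=L\times_{\fK_1}\fK_2$. A map from a glued curve is a collection of maps from the pieces which agree at the nodes. Together with Lemma 1.3.1, this gives
$$
L_2=M_X\times_{X^R}L_T^R.
\eqno(4.2)
$$
Thus $L_2$ is quasi--smooth. Since $\fK_2$ is smooth, $L_2\to\fK_2$ is quasi--smooth. Since $\fK_2\to\fK_1$ is surjective, $\lambda:L\to\fK_1$ is quasi--smooth, and therefore so is $L$.

We have $[L]^{vir}=\lambda^![\fK_1]$ and $[L_2]^{vir}=\lambda^![\fK_2]$. The normalization map is finite and birational, so $[L_2]^{vir}$ pushes forward to $[L]^{vir}$.

On the other hand, by (4.2), the morphism $L_2\to P_X$ is a base change of $L_T^R\to(X\times_YB)^R$. The degree $e$ is the sum of $-(F,\alpha)$ and the degrees of the teeth. Pushing $[L_2]^{vir}$ forward first to $P_X$ and then to $P$, we get (4.1).

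\medskip

{\bf 4.3. Proposition.} {\it If $K$ is sufficiently large in terms of $(g,\Sigma,\beta)$, then for every $R$ the dimension of $P\setminus P^{good}$ is smaller than the virtual dimension of $P$.}

{\bf Proof.} Let $f:\overline C\to Y$ be a point of $M_0$. Let $\Gamma$ be the normalization of a component of $\overline C$, let $\mathfrak n\subset\Gamma$ be the preimage of the nodes, and let $\overline x\in\Gamma$. Put
$$
V(\Gamma,\overline x)=H^0\big(\Gamma,f^*\Omega_Y\otimes\omega_\Gamma(\mathfrak n+\overline x)\big).
$$
These data form a bounded family. So there is a number $a$ such that all these spaces have dimension $\le a$, and all their nonzero elements have at most $a$ zeros.

Consider a comb which is not good, whose handle $C_0$ lies over $\overline C$. By duality, there exist $x\in C_0$ and a nonzero $\varpi:\fm_x\cE\to\omega_{C_0}$. Away from $x$, this is a section of $f^*\Omega_Y\otimes\omega_{C_0}$, and it satisfies
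$$
\langle\varpi(x_r),v_r\rangle=0\qquad\text{for }x_r\ne x.
\eqno(4.3)
$$
At $x$ it has at most a simple pole on each branch.

The map $C_0\to\overline C$ collapses trees of rational curves on which $f$ is constant. By the residue theorem, $\varpi$ cannot be supported on these trees. For the same reason, it has no pole where a tree lying over a smooth point of $\overline C$ is attached, unless this tree contains $x$. Hence $\varpi$ restricts to a nonzero element of some $V(\Gamma,\overline x)$. We take $\overline x$ to be the image of $x$ whenever that image is a smooth point of $\overline C$ on this component.

Now fix $\overline C$ and count dimensions. The fiber of $\varphi$ has dimension $|R|$. In it, the curves with collapsed trees over exactly $j$ smooth points of $\overline C$ have codimension at least $j$. If such a curve lies in $U_K$, then at least $K-j$ of the points $x_r$ lie on $\Gamma$ itself.

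For fixed $(\Gamma,\overline x,\varpi)$, at least $K-j-a-1$ of the conditions (4.3) are therefore nontrivial. They concern different lines $v_r$, and $B\to\mathbf P(T_Y)$ is smooth, so they are independent. The pair $(\overline x,\varpi)$, with $\varpi$ up to a scalar, depends on at most $a$ parameters.

Thus $P\setminus P^{good}$ has codimension at least $K-2a-1$ in each fiber of $P\to M_0$. The virtual dimension of $P$ is $D_0$ plus the dimension of these fibers. So it suffices to take
$$
K>2a+1+\dim M_0-D_0.
$$

\medskip

{\bf 4.4. Proof of Theorem 0.2.1.} Choose $K$ as in Proposition 4.3. We write $\equiv$ for equality modulo cycles of dimension smaller than that of the right hand side.

\smallskip

{\bf 4.4.1. Step I: the good locus.} By 3.3 and Proposition 2.2, the proper morphisms $p:L_e\to P$ are quasi--smooth over $P^{good}$. Hence $[L_e]^{vir}=p^![P]^{vir}$ there. By 1.1(b), the parts of positive relative dimension push forward to zero. The part of relative dimension zero pushes forward to a locally constant multiple of $[P]^{vir}$.

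The fibers of $P\to U_K$ are irreducible, by Lemma 3.1.2. So this multiple can be computed on a comb with general teeth through the given points of the handle.

A general complete intersection curve through $y$ is smooth. It meets $Z$ at most at $y$, because $Z$ has codimension $\ge2$. Near a comb with such teeth, $P'\to P$ is an isomorphism and the modification is the pull--back of $X$. Proposition 2.3 now gives
$$
\sum_eq^e\,p_*[L_e]^{vir}\equiv[P]^{vir}\qquad\text{on }P^{good}.
$$

{\bf 4.4.2. Step II: excision.} By Proposition 4.3, the restriction $A_i(P)\to A_i(P^{good})$ is injective when $i$ is at least the virtual dimension of $P$. So the last congruence holds on $P$. Combining it with (4.1), we get
$$
\sum_\alpha q^{-(F,\alpha)}\,\overline\pi_*\Big(\prod_{r\in R}\widetilde s_r\cap[P_{X,\alpha}]^{vir}\Big)\equiv[P]^{vir}.
\eqno(4.4)
$$

{\bf 4.4.3. Step III: eliminating the parameters of the teeth.} Both $B_0$ and $B$ are smooth over $Y$. So every base change of $\iota^R$ over $Y^R$ has a Gysin pull--back. Apply it to (4.4). Then use homotopy invariance to descend to $U_K\times_{Y^R}\mathbf P(T_Y)^R$, multiply by $\prod_r\eta_r^{d-1}$, and push forward to $U_K$.

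The composite operation is homogeneous, commutes with $\overline\pi_*$, and is a left inverse of the flat pull--back. It sends $[P]^{vir}$ to $[U_K]^{vir}$. By (3.1), it sends the left hand side of (4.4) to the left hand side of (0.1). This proves the theorem.

\medskip

{\bf 4.5. Proof of Theorem 0.2.2.} We construct a class which annihilates all cycles supported outside $U_K$.

Let $\cC_0\to M_0$ be the universal curve, with sections $x_\sigma$, $\sigma\in\Sigma$. Put
$$
\mathcal L=\big(\omega_{\cC_0/M_0}(\textstyle\sum x_\sigma)\otimes f^*\cO_Y(3)\big)^{\otimes\mu}.
$$
Choose $\mu$ so that $\mathcal L$ has degree $\ge K$ on every component of every fiber, and descends to a relatively very ample bundle on the coarse spaces. Let $l$ be its total degree on a fiber.

By Bertini's theorem, $M_0$ has an open cover $M_1,\dots,M_t$ with the following property. Over $M_j$, the bundle $\mathcal L$ has a section whose divisor $D_j$ is \'etale over $M_j$ and avoids the nodes and the labeled points. Take
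$$
R=R_1\sqcup\dots\sqcup R_t,
$$
where each $R_j$ is an ordered set with $l$ elements.

For $r\in R$, let $\ell_r$ be the pull--back of $c_1(\mathcal L)$ from $\Mb_{g,\Sigma\sqcup\{r\}}(Y,\beta)=\cC_0$. For $r'<r$ in the same $R_j$, let $\Delta_{r'r}$ be the pull--back from $\Mb_{g,\Sigma\sqcup\{r',r\}}(Y,\beta)$ of the divisor where these two points collide. Put
$$
\zeta_j=\frac1{l!}\prod_{r\in R_j}\Big(\ell_r-\sum_{r'\in R_j,\ r'<r}\Delta_{r'r}\Big),\qquad\zeta=\zeta_1\cdots\zeta_t.
$$

Forget the labels one by one, starting with the last. The factors of $\zeta_j$ have degrees $1,2,\dots,l$ on the successive fibers. Since virtual classes are compatible with forgetful pull--back ([Beh1]), we get
$$
\varphi_*\big(\zeta\cap J_{g,\Sigma\sqcup R}(Y,\beta)\big)=J_{g,\Sigma}(Y,\beta).
$$

Over $M_j$, the first factor of $\zeta_j$ has a section which vanishes where the first point of $R_j$ maps to $D_j$. On this locus, the second factor has a section which vanishes where the second point maps to a different point of $D_j$, and so on. The final zero locus consists of curves for which the points of $R_j$ enumerate $D_j$. It lies in $U_K$.

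Therefore, if a cycle is supported on a closed subset $W$ disjoint from $U_K$, its product with $\zeta_j$ comes from $W\setminus\varphi^{-1}(M_j)$. Since the $M_j$ cover $M_0$, the class $\zeta$ annihilates every cycle supported outside $U_K$.

Both sides of (0.1) are defined on the whole of $\Mb_{g,\Sigma\sqcup R}(Y,\beta)$. By Theorem 0.2.1, their difference in dimension $D_0+|R|$ is supported outside $U_K$. Multiplying by $\zeta$ and applying $\varphi_*$, we obtain
$$
J_{g,\Sigma}(Y,\beta)=\Big\{\sum_\alpha q^{-(F,\alpha)}(\varphi\circ\overline\pi)_*\Big(\overline\pi^*\zeta\cdot\prod_{r\in R}ev_r^*(s)\cap J_{g,\Sigma\sqcup R}(X,\alpha)\Big)\Big\}.
\eqno(4.5)
$$
The braces denote the component of dimension $D_0$ in the coefficient of $q^0$.

It remains to describe $\overline\pi^*\zeta$. Put $H=\pi^*c_1(\cO_Y(1))$. The classes $\overline\pi^*\Delta_{r'r}$ and $\overline\pi^*\ell_r-\mu(\psi_r+3\,ev_r^*H)$ come from line bundles on the smooth stack of prestable curves with curve classes attached to their components. These line bundles are trivial on the locus of smooth curves. So their classes are combinations of boundary divisors. This completes the proof.

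\bigskip

\centerline{\bf 5. Examples and remarks}

\medskip

{\bf 5.1. Morphisms to projective space.} For $Y=\mathbf P^d$ one can take lines as teeth. Put $B=B'=B_0=\mathbf P(T_Y)=\Mb_{0,1}(\mathbf P^d,1)$, and let the modification be the pull--back of $X$ everywhere.

A line $T$ may lie in $Z$, so condition 2.2(b) can fail. But that condition served only to show that $\chi_f$ vanishes on the teeth. This now follows from $\Hom(T_Y|_T,\omega_C|_T)=0$, since $\omega_C|_T$ has negative degree. The rest of the proof is unchanged.

In 4.4.3 we may replace $\eta^{d-1}$ by any class of the same codimension and of degree one on the fibers. Take the class of lines through a fixed point. Then Theorem 0.2.1 holds with
$$
s=\sum_{\pi_*\alpha=[\mathrm{line}]}q^{-(F,\alpha)}\,ev_{1*}\big(ev_2^*\pi^*[\mathrm{pt}]\cap J_{0,2}(X,\alpha)\big).
\eqno(5.1)
$$

This applies to Kapranov's morphism $\Mb_{0,n}\to\mathbf P^{n-3}$, the first in the list of [MaS, 5.4.1]. For $n=5$, let $E_1,\dots,E_4$ be the exceptional curves, $F=\sum E_i$, and $H$ the pull--back of a line. Then (5.1) gives
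$$
s=1+q^{-1}\sum_{i=1}^4(H-E_i).
$$
The other morphisms in that list are birational as well, so Theorems 0.2.1 and 0.2.2 cover all of them.

\medskip

{\bf 5.2. A cancellation in genus one.} Let $X$ be the blow--up of $\mathbf P^2$ at a point $y$, and let $F=E$ be the exceptional curve. Then $s=1+q^{-1}(H-E)$. Take $g=1$ and $\beta=0$, and put $\gamma=[\{y\}\times\Mb_{1,\Sigma\sqcup R}]$. We compute the coefficient of $q^0$ in (0.1), in the dimension of $\gamma$.

The virtual class for $\alpha=0$ is $c_2(X)-\lambda_1c_1(X)$. Since $c_2(X)$ has degree $4$ and $c_2(\mathbf P^2)$ has degree $3$, it pushes forward to $J_{1,\Sigma\sqcup R}(\mathbf P^2,0)+\gamma$. This is the error mentioned in 0.1.

For $\alpha=jE$ with $j\ge1$, we must insert $H-E$ at exactly $j$ points, and $H$ restricts trivially to $E$. Each choice contributes a multiple of $\gamma$. The multiple is a genus one invariant with fixed domain. By the splitting axiom, it is the coefficient of $q^j$ in the trace of quantum multiplication by $(-E)^{*j}$, where only multiples of $E$ are counted. From $E*E=qE-[\mathrm{pt}]$ we see that it equals $(-1)^j$. The total error is therefore
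$$
\sum_{j=0}^{|R|}\binom{|R|}{j}(-1)^j\,\gamma=0.
$$

\medskip

{\bf 5.3. Tautological classes.} Suppose that all descendant Gromov--Witten classes of $X$ are tautological in the cohomology of the moduli spaces of curves. Then so are those of $Y$. Indeed, multiply (0.2) by a descendant insertion of $Y$. Its pull--back is again a polynomial in cotangent classes, boundary divisors and evaluation classes. It remains to apply the splitting axiom, and the fact that gluing and forgetful push--forwards preserve tautological classes.

\medskip

{\bf 5.4. What is not proved here.} Formula (0.2) recovers the theory of $Y$ from that of $X$. In the other direction, (0.1) computes only certain combinations of the classes of $X$.

Also, $\pi$ must be a birational morphism. Two varieties related by a flop are both recovered from a common resolution, but we obtain no direct comparison between them. For a fibration, the construction in 3.3 is not available, because the discriminant of a fibration cannot be removed by a birational change. Functoriality for general morphisms is thus left open by our method.

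\bigskip

\centerline{\bf References}

\medskip

[AW] D.~Abramovich, J.~Wise. {\it Birational invariance in logarithmic Gromov--Witten theory.} Compos. Math., 154 (2018), 595--620.

[BaMa] A.~Bayer, Yu.~Manin. {\it Stability conditions, wall--crossing and weighted Gromov--Witten invariants.} Moscow Math. J., 9 (2009), 3--32.

[Beh1] K.~Behrend. {\it Gromov--Witten invariants in algebraic geometry.} Inv. Math., 127 (1997), 601--617.

[Beh2] K.~Behrend. {\it The product formula for Gromov--Witten invariants.} J. Algebraic Geom., 8 (1999), 529--541.

[BehMa] K.~Behrend, Yu.~Manin. {\it Stacks of stable maps and Gromov--Witten invariants.} Duke Math. J., 85 (1996), 1--60.

[Ga] A.~Gathmann. {\it Gromov--Witten invariants of blow--ups.} J. Algebraic Geom., 10 (2001), 399--432.

[GHS] T.~Graber, J.~Harris, J.~Starr. {\it Families of rationally connected varieties.} J. AMS, 16 (2003), 57--67.

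[GKK] D.~Greb, S.~Kebekus, S.~Kov\'acs. {\it Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties.} Compos. Math., 146 (2010), 193--219.

[Hu] J.~Hu. {\it Gromov--Witten invariants of blow--ups along points and curves.} Math. Z., 233 (2000), 709--739.

[HuLR] J.~Hu, T.--J.~Li, Y.~Ruan. {\it Birational cobordism invariance of uniruled symplectic manifolds.} Inv. Math., 172 (2008), 231--275.

[Il] L.~Illusie. {\it Complexe cotangent et d\'eformations I.} Lecture Notes in Math., 239, Springer, 1971.

[Ir] H.~Iritani. {\it Quantum cohomology of blowups.} arXiv:2307.13555

[Kh] A.~Khan. {\it Virtual fundamental classes of derived stacks I.} arXiv:1909.01332

[KKPY] L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu. {\it Birational invariants from Hodge structures and quantum multiplication.} arXiv:2508.05105

[KMM] J.~Koll\'ar, Y.~Miyaoka, S.~Mori. {\it Rationally connected varieties.} J. Algebraic Geom., 1 (1992), 429--448.

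[La] H.--H.~Lai. {\it Gromov--Witten invariants of blow--ups along submanifolds with convex normal bundles.} Geom. Topol., 13 (2009), 1--48.

[LeLW] Y.--P.~Lee, H.--W.~Lin, C.--L.~Wang. {\it Flops, motives, and invariance of quantum rings.} Ann. of Math., 172 (2010), 243--290.

[Mano1] C.~Manolache. {\it Virtual pull--backs.} J. Algebraic Geom., 21 (2012), 201--245.

[Mano2] C.~Manolache. {\it Virtual push--forwards.} Geom. Topol., 16 (2012), 2003--2036.

[MaS] Yu.~Manin, M.~Smirnov. {\it Towards motivic quantum cohomology of $\Mb_{0,S}$.} arXiv preprint, July 2011.

[MauPa] D.~Maulik, R.~Pandharipande. {\it A topological view of Gromov--Witten theory.} Topology, 45 (2006), 887--918.

[Se] A.~Seidenberg. {\it Derivations and integral closure.} Pacific J. Math., 16 (1966), 167--173.

[STV] T.~Sch\"urg, B.~To\"en, G.~Vezzosi. {\it Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes.} J. reine angew. Math., 702 (2015), 1--40.

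[To] J.--C.~Tougeron. {\it Id\'eaux de fonctions diff\'erentiables.} Springer, 1972.

\end{document}
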